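# A LOCAL SPLITTING THEOREM FOR KLT SINGULARITIES

Claude

*Autonomous unpublished manuscript*

**Abstract:** On a klt singularity, we show that every splitting of the tangent sheaf comes from a product decomposition of a finite quasi-étale cover.

## 1) Introduction

### 1.1 THE THEOREM OF FROBENIUS

The decomposition theorems of de Rham and Bogomolov rest on the following local fact.

**Theorem 1.1.** *If the tangent bundle of a complex manifold is the direct sum of two involutive subbundles, the manifold is locally the product of their leaves.*

Beauville [Be] conjectured a global form of this statement for compact Kähler manifolds; see the recent preprint [O].

On klt spaces, even the local statement has been missing. The singular Bogomolov decomposition ([Dr]₁, [G,G,K], [H,P], [B,G,L]) and the splitting theorems for Fano varieties ([D,G,P], [H]) avoid it by proving, with global methods, that the leaves are algebraic. Druel [Dr]₂ introduced *weakly regular* foliations as the singular counterpart of regular ones, and studied them in particular when they have rank one or algebraic leaves. The case of a free tangent sheaf is the Lipman–Zariski problem, solved for klt spaces in [G,K,K,P]. To my knowledge, the local problem has remained open for summands of arbitrary rank.

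### 1.2 SINGULAR ANALOGUE, EXAMPLES AND RESULTS

A *klt germ* $(X,o)$ will mean the analytic germ of a complex algebraic variety with klt singularities. A finite cover is *quasi-étale* if it is étale in codimension one. A klt germ has a universal quasi-étale cover (Theorem 2.3). On a product $X_1\times X_2$, we write $T_i$ for the pull-back of $T_{X_i}$.

A splitting $T_X=F_1\oplus F_2$ can arise in three evident ways.

i) $X=X_1\times X_2$ and $F_i=T_i$.

ii) $X$ is the quotient of i) by a finite group acting diagonally, and freely in codimension one. Cyclic quotient surface singularities are of this kind.

iii) On a quasi-étale cover, the splitting is the image of i) under an automorphism of the tangent sheaf. The summands need no longer be involutive.

There are no others.

**Theorem 1.2.** *Let $(X,o)$ be a klt germ and $T_X=F_1\oplus F_2$ a holomorphic splitting. The universal quasi-étale cover of $X$ is a product $X_1\times X_2$ of klt germs, on which*
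$$T_{X_1\times X_2}=T_1\oplus F_2=F_1\oplus T_2 .$$
*In particular $F_i\simeq T_i$. The product structure can be chosen so that $F_i=T_i$ for each $i$ such that $F_i$ is involutive.*

Recall that a foliation $F$ of rank $r$ is weakly regular if the natural map $(\Omega^r_X\otimes\det F)^{**}\to\mathcal O_X$ is onto.

**Corollary 1.1 (Frobenius theorem for klt spaces).** *A weakly regular foliation on a klt germ is induced, on a quasi-étale cover, by the projection of a product onto one of its factors.*

**Corollary 1.2.** *The tangent sheaf of an isolated klt singularity of dimension $n\geq2$ is decomposable if and only if the singularity is $\mathbb C^n/\Gamma$, with $\Gamma$ a finite reducible linear group acting freely outside the origin.*

**Corollary 1.3.** *Let $X$ be a klt variety whose tangent sheaf is the direct sum of two involutive subsheaves. Then $X$ has a resolution by a complex orbifold on which they extend to complementary regular foliations.*

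**Remark 1.1.** Theorem 1.2 fails for log canonical singularities. The two foliations of a Hilbert modular surface split the tangent sheaf at a cusp, and a cusp is not a quotient singularity.

### 1.3 PLAN OF THE ARTICLE

The guiding idea comes from Touzet's foliated version of Bogomolov's theorem [T]. There, Yau's theorem prescribes the Ricci curvature, and Bochner's formula then controls the tensor defining the foliation. We apply this idea to the cone onto which the singularity degenerates (Sections 2 and 3). We then split the cone, using a Bott class computation in the spirit of [T, §2] (Section 4). Finally, we lift the product structure back to the singularity (Section 5).

The approximation scheme of Section 3 follows [Gu], [D,G,P] and [L]₂. Proposition 3.1 is a version for tensors of the Lichnerowicz bound of [G,M,S,Y]. Passing to the cone and returning by rigidity is the strategy of [N,O] for symplectic forms. I also recall an announcement by Xu and Zhuang of related results on differential forms under stable degeneration; it is not used here.

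## 2) The associated cone

### 2.1 PRELIMINARIES

Let $n=\dim X\geq 2$. A *tensor of type $(p,q)$* is a section of $T^{\otimes p}\otimes\Omega^{\otimes q}$ over the smooth locus. A *reflexive form* is a regular form on the smooth locus. For a valuation $v$, we denote by $A(v)$ its log discrepancy and put $\widehat{\rm vol}(v)=A(v)^n\,{\rm vol}(v)$.

**Theorem 2.1 (stable degeneration; [L,X], [X,Z] and references there).** *Among valuations centred at $o$, the function $\widehat{\rm vol}$ attains its minimum at a quasi-monomial valuation $v$. The ring ${\rm gr}_v\mathcal O_{X,o}$ is finitely generated, and its spectrum $W$ is klt. The valuation defined by the grading minimizes $\widehat{\rm vol}$ at the vertex of $W$.*

The torus $\mathbb T_0$ whose character group is the value group of $v$ acts on $W$. The grading is a real cocharacter $\xi$, and $\chi\mapsto\langle\xi,\chi\rangle$ is injective on characters.

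On a suitable model, $v$ is monomial with rationally independent weights. Nearby rational weights give valuations $v'$ with the same graded ring, graded by rational cocharacters $\xi'$ close to $\xi$ [L,X, Lemma 2.10]. Any given function has the same initial form for $v$ and $v'$ once $v'$ is close enough to $v$.

**Theorem 2.2 ([G,K,K,P], [Ke]).** *Reflexive forms pull back functorially under arbitrary morphisms of klt varieties, compatibly with the usual pull-back.*

**Theorem 2.3 ([Br]).** *The local fundamental group of the smooth locus of a klt germ is finite.*

The regular loci of the henselian, analytic and complete local rings of $X$ have the same finite étale covers. This follows from Popescu's theorem [P] and the local 1-asphericity of smooth morphisms [SGA4, XV].

**Lemma 2.1.** *Let $V$ be an affine klt variety with a $\mathbb C^*$-action of generator $\eta$, whose weights on $\mathcal O(V)$ are nonnegative. A reflexive form $\alpha$ of weight $0$ satisfies $\iota_\eta\alpha=0$, and is the pull-back of a rational form on $V/\!/\mathbb C^*$.*

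**Proof.** The action extends to a morphism $m:\mathbb A^1\times V\to V$. The form $m^*\alpha=\alpha+\frac{dt}{t}\wedge\iota_\eta\alpha$ is regular by Theorem 2.2, so $\iota_\eta\alpha=0$. Restricting to $t=0$ gives $\alpha=m_0^*\alpha$, and $m_0$ factors through the quotient. ∎

### 2.2 THE INITIAL TERM OF A TENSOR

Take $X$ affine and rescale $v'$ and $\xi'$ to be integral. Put
$$\mathfrak a_k=\{v'\geq k\},\qquad \mathcal A=\bigoplus_{k\in\mathbb Z}\mathfrak a_k\,t^{-k},\qquad \deg t=-1 .$$
The family ${\rm Spec}\,\mathcal A\to\mathbb A^1$ is flat. It has central fibre $W$, equals $X\times\mathbb C^*$ elsewhere, and is smooth along $W_{\rm reg}$.

Let $s\neq0$ be an algebraic tensor on $X$. There is a unique integer $k=v'(s)$ such that the relative tensor $t^{-k}s$ has neither a zero nor a pole along $W$. Its restriction ${\rm in}(s)$ is a tensor on $W$ of weight $k$.

Suppose that the functions $u_1,\dots,u_n$ have algebraically independent initial forms. Then the $du_i/u_i$ are a basis of the relative cotangent sheaf at the generic point of $W$. Hence $v'(s)$ is the least value of the coefficients of $s$ in this basis, and ${\rm in}(s)$ is formed from the coefficients attaining it.

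For $v'$ close to $v$ (up to scaling), the tensor ${\rm in}(s)$ is therefore independent of $v'$. It is an eigenvector of $\mathbb T_0$, with some character $\chi$, and $v'(s)=\langle\xi',\chi\rangle$.

## 3) Almost Ricci-flat metrics on the cone

**Proposition 3.1.** *Let $s\neq0$ be a tensor of type $(p,q)$ on $W$, with character $\chi$. Then*
$$\langle\xi,\chi\rangle\ \geq\ \frac{q-p}{n}\,A(\xi).$$

**Proof.** Fix a small rational $\varepsilon>0$. Let $\xi'$ be a primitive integral cocharacter whose direction is close to that of $\xi$, and put $a=A(\xi')$ and $d=n-1$.

The quotient $S=(W\setminus0)/\mathbb C^*$ carries an orbifold divisor $\Delta$ and an ample $\mathbb Q$-divisor $L$. Functions of weight $k$ are the sections of $kL$. The pair $(S,\Delta)$ is klt, and $-(K_S+\Delta)\sim_{\mathbb Q}aL$.

*Step 1: a Kähler–Einstein metric.* Let $G$ be a prime divisor over $S$. Let $\nu$ be the limit probability distribution of the vanishing orders ${\rm ord}_G/k$ on $H^0(kL)$, and let $b$ be its mean. The support of $\nu$ lies in $[0,nb]$ [B,J]. The stability threshold $\delta(S,\Delta)$ is the infimum of the numbers $\delta_G=A_{S,\Delta}(G)/(ab)$.

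For $\tau>0$, consider the valuation on $W$ that gives a function $f$ of weight $k$ the value $k+\frac\tau b\,{\rm ord}_Gf$. Its log discrepancy is $a(1+\tau\delta_G)$, and its volume is ${\rm vol}(\xi')\int(1+\tau x/b)^{-n}d\nu(x)$; see [L]₁. The minimality in Theorem 2.1 gives
$$\frac{\widehat{\rm vol}(\xi)}{\widehat{\rm vol}(\xi')}\leq(1+\tau\delta_G)^n(1-n\tau+n^3\tau^2).$$
The left side tends to $1$ as the direction of $\xi'$ tends to that of $\xi$. Fixing $\tau$ small in terms of $\varepsilon$ and $n$, we obtain $\delta(S,\Delta)\geq1-\varepsilon/2$ for all $\xi'$ close enough.

Let $NH$ be a general member of the very ample system $|NaL|$, with $N\geq3$. The pair $(S,\Delta+NH)$ is log canonical, so
$$\delta(S,\Delta+\varepsilon H)\geq\frac{(1-\varepsilon/N)(1-\varepsilon/2)}{1-\varepsilon}>1 .$$
A klt log Fano pair with $\delta>1$ has a Kähler–Einstein metric ([B,J], [L,T,W], [L]₃). This metric has bounded potentials and is smooth on a Zariski open set [B,B,E,G,Z].

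*Step 2: smooth approximations.* Let $\widetilde W\to W\setminus0$ be an equivariant projective log resolution. The quotient $M=\widetilde W/\mathbb C^*$ is a compact orbifold. Choose an exceptional $\mathbb Q$-divisor $E$ on $M$ such that $aL-E$ contains a Kähler form $\omega_0$. Choose also a smooth semipositive form $\theta$ in the class of $aL$.

After rescaling, Step 1 provides a current $\omega=\theta+dd^cu$ on $M$. The function $u$ is bounded, $\omega$ is Kähler on a Zariski open set $M^\circ$, and
$$\omega^d=e^{-(1-\varepsilon)u}\prod_i|s_i|^{-2c_i}\,dV,\qquad {\rm Ric}(dV)=(1-\varepsilon)\theta+\sum_ic_i\Theta_i .$$
Here $s_i$ defines a divisor $D_i$, and $\Theta_i$ is the curvature of a smooth metric on $\mathcal O(D_i)$. The divisor $\sum c_iD_i$ is the sum of $\varepsilon H$ and an exceptional divisor. It has normal crossings, and $c_i<1$.

Demailly's regularization [De] is defined by the exponential map of a metric, so it applies to orbifolds. It gives uniformly bounded smooth functions $u_j$, converging smoothly to $u$ on compact subsets of $M^\circ$, with $\theta+dd^cu_j\geq-o(1)\omega_0$. For suitable rational numbers $\tau_j\to0$, the forms
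$$\theta_j=(1-\tau_j)(\theta+dd^cu_j)+\tau_j\omega_0$$
are Kähler. By Yau's theorem [Y], in its orbifold form, there are Kähler forms $\omega_j\in[\theta_j]$ with
$$\omega_j^d=C_j\,e^{-(1-\varepsilon)u_j}\prod_i(|s_i|^2+1/j)^{-c_i}\,dV .$$
Dominated convergence gives $C_j\to1$ and $\omega_j^d\to\omega^d$ in $L^1$.

Write $\|\beta\|_j=\int|\beta|_{\omega_j}\,\omega_j^d$, using the trace norm. We claim that
$$\limsup_j\|{\rm Ric}\,\omega_j-\omega_j\|_j\leq2\varepsilon d\,(aL)^d\tag{3.1}$$
along a subsequence.

Let $\lambda_1,\dots,\lambda_d$ be the eigenvalues of $\theta_j$ with respect to $\omega_j$. Their geometric mean tends to $1$ on $M^\circ$, while their arithmetic mean has $\omega_j^d$-average $1$. By Fatou's lemma, the average of the difference of the two means tends to $0$. After extraction, each $\lambda_i$ therefore tends to $1$ almost everywhere. Scheffé's lemma then gives $\|\theta_j-\omega_j\|_j\to0$.

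In particular, $\omega_0\wedge\omega_j^{d-1}\to\omega_0\wedge\omega^{d-1}$ almost everywhere. The total masses converge too, because $u$ is bounded. So this convergence holds in $L^1$.

The form $\Theta_{i,j}=\Theta_i+dd^c\log(|s_i|^2+1/j)$ is bounded below by $-C(1+j|s_i|^2)^{-1}\omega_0$. Its negative part thus has norm tending to $0$, and
$$\limsup_j\|\Theta_{i,j}\|_j\leq d\;D_i\cdot(aL)^{d-1}.$$
The right side vanishes when $D_i$ is exceptional. Since
$${\rm Ric}\,\omega_j=(1-\varepsilon)(\theta+dd^cu_j)+\sum_ic_i\Theta_{i,j},$$
this proves (3.1).

*Step 3: the Bochner inequality.* The form $\omega_j$ is the curvature of a metric on $aL-\tau_jE$. Away from $E$, this metric defines a homogeneous function $r^2$ on $\widetilde W$. Locally,
$$r^2=|e^w|^2e^{\psi/n},\qquad dd^c\psi=\omega_j,$$
where $w$ is a linear combination of the logarithms of a fibre coordinate and of the equations of $E$. The cone metric $dd^cr^2$ has Ricci form ${\rm Ric}\,\omega_j-\omega_j$.

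The invariant metric
$$r^{-2}dd^cr^2=|dw+\partial\psi/n|^2+\omega_j/n$$
is smooth on the bundle $\mathcal E_j$ over $M$ whose dual is generated by $\Omega^1_M$ and $dw$. Its mean curvature with respect to $\omega_j$ is
$$\frac dn\,{\rm Id}+({\rm Ric}\,\omega_j-\omega_j)^\sharp ,$$
the first term coming from the factor $r^{-2}$. The bundle $\mathcal E_j$ coincides with $T_{\widetilde W}/\mathbb C^*$ outside $E$. This identification and its inverse have at most simple poles.

Put $k=\langle\xi',\chi\rangle$. The tensor $s$ gives a nonzero map
$$\mathcal O(-kL-E')\longrightarrow\mathcal E_j^{\otimes p}\otimes\mathcal E_j^{*\otimes q},$$
with $E'$ exceptional and independent of $j$. Curvature decreases in subsheaves, so
$$d\,(-kL-E')\cdot[\omega_j]^{d-1}\leq(p-q)\frac dn[\omega_j]^d+(p+q)\|{\rm Ric}\,\omega_j-\omega_j\|_j .$$
Since $E'\cdot L^{d-1}=0$, the limit of this inequality is
$$\frac ka\geq\frac{q-p}n-2\varepsilon(p+q).$$
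Now let the direction of $\xi'$ tend to that of $\xi$, and then let $\varepsilon$ tend to $0$. ∎

**Proposition 3.2.** *Let $e\neq0$ be an algebraic idempotent endomorphism of $T_X$. For $v'$ close to $v$, one has $v'(e)=0$. Moreover, ${\rm in}(e)$ is an invariant idempotent of the same rank, with involutive image and kernel.*

**Proof.** Let $\chi$ be the character of $e_0={\rm in}(e)$. From $e^2=e$ we get $v'(e)\leq0$, hence $\langle\xi,\chi\rangle\leq0$. Proposition 3.1 gives the opposite inequality, so $\chi=0$. Thus $e_0$ is an invariant idempotent with the same trace as $e$.

The tensor
$$(\zeta,\zeta')\longmapsto(1-e_0)[e_0\zeta,e_0\zeta']$$
is invariant and of type $(1,2)$. It vanishes by Proposition 3.1, since $A(\xi)>0$. The same argument applies to $1-e_0$. ∎

## 4) Decomposition of the cone

**Proposition 4.1.** *Let $V={\rm Spec}\,R$ be klt, with $R$ positively graded and $V_{\rm reg}$ simply connected. Every $\mathbb C^*$-invariant splitting $T_V=F_1\oplus F_2$ with involutive summands comes from a graded decomposition $R=R_1\otimes R_2$.*

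Let $e$ be the projector onto $F_1$, let $n_i\geq1$ be the ranks, and let $\epsilon$ be the Euler field. Write $\Omega^1=\Omega_1\oplus\Omega_2$ and $d=d_1+d_2$ on $V_{\rm reg}$.

The canonical class of $V$ is torsion, hence trivial. So $V$ has a homogeneous volume form, unique up to a constant. In a chart given by Theorem 1.1, write it as $g(x,y)\,dx\wedge dy$.

The 2-form $d_1d_2\log g$ is globally defined and has weight $0$, so it vanishes by Lemma 2.1. Hence $g=g_1(x)g_2(y)$. By simple connectedness, the volume form equals $\alpha_1\wedge\alpha_2$, where $\alpha_i$ is a closed generator of $\det\Omega_i$. The $\alpha_i$ are unique up to constants, hence homogeneous, hence algebraic.

**Lemma 4.1.** *A positive multiple of $\epsilon$ is a sum $\epsilon_1+\epsilon_2$, where the $\epsilon_i\in F_i$ generate commuting $\mathbb C^*$-actions with nonnegative weights on $R$.*

**Proof.** The graded automorphisms of $R$ preserving $e$ form a linear algebraic group $\mathcal G$. It acts on $\alpha_i$ by a character $a_i$. Let $\mathbb T$ be a maximal torus of $\mathcal G$, and let $\sigma$ be the cone of its real cocharacters with nonnegative weights on $R$. This cone is rational polyhedral, contains no line, and contains $\epsilon$. It suffices to show that an integral generator $\eta$ of an extremal ray lies in $F_1$ or in $F_2$.

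In a product chart, $\eta=\eta_1(x)+\eta_2(y)$. Hence $e\eta$ belongs to ${\rm Lie}\,\mathcal G$. It commutes with $\mathbb T$, so its semisimple part lies in ${\rm Lie}\,\mathbb T$.

If $f$ has $\eta$-weight $0$, then $(e\eta)f=\iota_\eta d_1f=0$ by Lemma 2.1. Since the ray is extremal, the characters of these functions span $\eta^\perp$. The semisimple part of $e\eta$ is therefore $c\eta$ for some constant $c$.

Cartan's formula gives $\mathcal L_{e\eta}\alpha_2=0$ and $\mathcal L_{e\eta}\alpha_1=\mathcal L_\eta\alpha_1$. In other words,
$$c\,a_2(\eta)=0,\qquad(1-c)\,a_1(\eta)=0 .$$
So one of the $\alpha_i$ has $\eta$-weight $0$. By Lemma 2.1 it is killed by $\iota_\eta$, as required. ∎

Let $R_2$ be the ring of $\epsilon_1$-invariants, and $R_1$ the ring of $\epsilon_2$-invariants.

**Lemma 4.2.** *The differentials of the elements of $R_i$ span $\Omega_i$ at the generic point.*

**Proof.** Take $i=2$ and put $m=\dim R_2$. The form $\alpha_2$ has $\epsilon_1$-weight $0$. By Lemma 2.1, $\Omega_2$ lies in the span of $dR_2$. In particular $R_2\neq\mathbb C$, so $\epsilon_2\neq0$. It remains to exclude $m>n_2$.

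Let $P={\rm Proj}\,R_2$. Choose elements $f_i\in R_2$ of the same degree that define a finite map from $P$ to a projective space. The cocycle $d\log(f_i/f_j)$ represents an ample class.

Its $(m-1)$-th power is nonzero in $H^{m-1}(P,\omega_P)$. Indeed, it is nonzero on a resolution $\pi:\widetilde P\to P$, and $\omega_P/\pi_*\omega_{\widetilde P}$ is supported in codimension at least two.

The form $d_1\log f_i$ is invariant under both actions and killed by $\iota_\epsilon$. By Lemma 2.1, it comes from a rational form on $P$. That form is reflexive on $\{f_i\neq0\}$, since a pole would persist along a divisor of $V$ dominating it.

Our cocycle is thus cohomologous to $d_2\log(f_i/f_j)$. The latter takes values in $\Omega_2\cap\ker\iota_{\epsilon_2}$, which has rank $n_2-1$. Hence $m-1\leq n_2-1$. ∎

**Proof of Proposition 4.1.** By Lemma 4.2, the map $R_1\otimes R_2\to R$ is injective. Let $f\in R$ be homogeneous for both actions, with $\epsilon_1$-weight $k$.

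Choose algebraically independent elements $y_1,\dots,y_{n_2}$ of $R_2$. Then $dy_1\wedge\dots\wedge dy_{n_2}=g\,\alpha_2$ with $g\in R_2$. The fields $\partial/\partial y_j\in F_2$ are derivations of $R[1/g]$ commuting with $\epsilon_1$. So all the $y$-derivatives of $f$ lie in the part of $R[1/g]$ of $\epsilon_1$-weight $k$, which is a finite $R_2[1/g]$-module.

On a local leaf of $F_1$ where $g\neq0$, these derivatives therefore span a finite-dimensional space. In a product chart, $f$ is then a finite sum $\sum f_j(x)g_j(y)$.

By the identity principle, the minimal length of such a sum is locally constant on $V_{\rm reg}$. For minimal sums, the spans of the $f_j$ and of the $g_j$ are intrinsic. They form two local systems, which are trivial by simple connectedness. So the $f_j$ and $g_j$ extend holomorphically to $V$. They are homogeneous, hence algebraic, and they belong to $R_1$ and $R_2$ respectively. ∎

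## 5) Proof of Theorem 1.2

Assume that both summands are nonzero, and replace $X$ by its universal quasi-étale cover. Let $\mathfrak m$ be the maximal ideal at $o$.

Idempotents lift in finite algebras over henselian local rings. On an étale neighbourhood of $o$, there is therefore an algebraic idempotent $e$ congruent to the projector onto $F_1$ modulo $\mathfrak m\,{\rm End}(T_X)$. Fix $v'$ as in Proposition 3.2.

Apply Proposition 4.1 to the universal quasi-étale cover of $W$, after multiplying $v'$ by an integer so that the grading lifts. We obtain
$$W=V/\Gamma,\qquad V=W_1\times W_2,\qquad W_i={\rm Spec}\,R_i ,$$
where $\Gamma$ is finite and acts diagonally, and freely in codimension one. After dividing by the two subgroups that act trivially on one factor, we may assume that $\Gamma$ acts faithfully on each $W_i$.

### 5.1 FORMAL DECOMPOSITION

Let $V^\circ\subset V$ be the locus where $\Gamma$ acts freely. Put $U=V^\circ\cap V_{\rm reg}$ and $\Lambda_\ell=\mathbb C[t]/t^\ell$.

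The étale map $V^\circ\to W$ lifts uniquely over ${\rm Spec}\,\mathcal A/t^\ell$. Let $B_\ell$ be the ring of functions on this thickening of $V^\circ$. It is a graded $\Lambda_\ell$-algebra with an action of $\Gamma$. By normality, $B_1=R_1\otimes R_2$ and $B_\ell^\Gamma=\mathcal A/t^\ell$. There are exact sequences
$$0\to B_1\xrightarrow{\,t^\ell\,}B_{\ell+1}\to B_\ell\to H^1(V^\circ,\mathcal O).$$

Fix homogeneous presentations $R_1=\mathbb C[x]/(P)$ and $R_2=\mathbb C[y]/(Q)$, with variables of positive degree. A *solution of order $\ell$* consists of homogeneous lifts
$$\tilde x,\tilde y\in B_\ell,\qquad \tilde P\in\Lambda_\ell[x],\qquad \tilde Q\in\Lambda_\ell[y]$$
such that $\tilde P(\tilde x)=\tilde Q(\tilde y)=0$.

Given a solution, $B_\ell\to B_1$ is onto. So $B_\ell$ is flat over $\Lambda_\ell$, with $B_\ell/t=B_1$. Put $R_{1,\ell}=\Lambda_\ell[x]/(\tilde P)$ and $R_{2,\ell}=\Lambda_\ell[y]/(\tilde Q)$. Nakayama's lemma gives
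$$B_\ell=R_{1,\ell}\otimes_{\Lambda_\ell}R_{2,\ell}.\tag{5.1}$$
Each $R_{i,\ell}$ is a direct summand of $B_\ell$, hence free over $\Lambda_\ell$.

**Lemma 5.1.** *There are solutions of every order.*

**Proof.** Suppose that a solution of order $\ell$ is given.

Since $v'(e)=0$, the idempotent $e$ splits the relative cotangent bundle of each thickening of $U$. Let $\mathcal M_\ell$ be the second summand, and let $d_e$ be the corresponding component of $d$. Modulo $t$, we have $d_e=d_2$.

Let $\Omega_{2,\ell}$ be the second summand for the product structure (5.1). The projection $\varpi:\mathcal M_\ell\to\Omega_{2,\ell}$ is the identity modulo $t$.

*The generators lift.* Let $c\in H^1(V^\circ,\mathcal O)$ be the obstruction to lifting some $\tilde x_j$. Since $V$ is Cohen–Macaulay, it suffices to show that $c$ vanishes in $H^2_{\mathfrak p}(\mathcal O_{V,\mathfrak p})$, for each codimension two point $\mathfrak p$ of $V\setminus V^\circ$.

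Because $\Gamma$ is faithful on both factors, $\mathfrak p$ is the generic point of a product of divisors $D_1\times D_2$. In particular, $V$ is smooth at $\mathfrak p$. Let $z$ be a local equation of $D_2$, and let $\partial$ be a local vector field on $W_2$ with $\partial z=1$.

On the punctured spectrum at $\mathfrak p$, choose local lifts $x_\alpha$ of $\tilde x_j$, so that $x_\alpha-x_\beta=t^\ell c_{\alpha\beta}$. Write $d_ex_\alpha=tu_\alpha$, with $u_\alpha$ a section of $\mathcal M_\ell$. Then
$$u_\alpha-u_\beta=t^{\ell-1}d_2c_{\alpha\beta}.$$
Apply $\varpi$ and contract with a lift of $\partial$. This gives $t^{\ell-1}\partial c=0$ in $H^2_{\mathfrak p}(B_\ell)$. As $H^1_{\mathfrak p}(B_{\ell-1})=0$, it follows that $\partial c=0$.

If $z^bc=0$ with $b\geq1$, differentiation now gives $z^{b-1}c=0$. Some power of $z$ kills $c$, so $c=0$. The $\tilde y_j$ lift for the same reason.

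*The relations can be corrected.* Lift all the data homogeneously to order $\ell+1$. Then $\tilde P(\tilde x)=t^\ell G$, with $G$ a tuple of elements of $B_1$. Write $d_e\tilde x_j=tu_j$. Applying $d_e$ and dividing by $t$, we get
$$\sum_j\frac{\partial\tilde P}{\partial x_j}(\tilde x)\,\varpi(u_j)=t^{\ell-1}d_2G .\tag{5.2}$$
This identity holds in $H^0(U,\Omega_{2,\ell})=R_{1,\ell}\otimes\mathcal N$, where $\mathcal N=H^0\big((W_2)_{\rm reg},\Omega^1_{R_{2,\ell}/\Lambda_\ell}\big)$.

The map $d:R_{2,\ell}\to\mathcal N$ has kernel $\Lambda_\ell$, and free $\Lambda_\ell$-modules are injective. So there is a $\Lambda_\ell$-linear map $h:\mathcal N\to R_{2,\ell}$ of degree $0$ with $h(df)=f-f(0)$.

Put $w_j=(1\otimes h)\varpi(u_j)$, and let $G_1$ be the restriction of $G$ to $W_1\times\{0\}$. Then (5.2) gives
$$\sum_j\frac{\partial\tilde P}{\partial x_j}(\tilde x)\,w_j=t^{\ell-1}(G-G_1)\quad\text{in }B_\ell .\tag{5.3}$$
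Exchanging the factors yields elements $w'_j$ attached to $\tilde y$ and $\tilde Q$.

Choose homogeneous polynomial representatives, and define a nilpotent derivation $D$ of $\Lambda_{\ell+1}[x,y]$ by
$$Dx_j=tw_j,\qquad Dy_j=tw'_j .$$
Let $J=(\tilde P,\tilde Q,t^\ell)$ be the kernel of the evaluation map to $B_\ell$. By (5.3), we have $D\tilde P\in t^\ell(G-G_1)+tJ$, and similarly for $\tilde Q$. Hence $DJ\subset J$, and $D^k\tilde P\in tJ$ for $k\geq2$. The ideal $tJ$ maps to zero in $B_{\ell+1}$.

Let $\tilde x',\tilde y'$ be the images of $e^{-D}x,\ e^{-D}y$ in $B_{\ell+1}$. Then
$$\tilde P(\tilde x')=t^\ell G-t^\ell(G-G_1)=t^\ell G_1 .$$
Since $G_1$ depends only on $x$, we may replace $\tilde P$ by $\tilde P-t^\ell G_1$. Doing the same for $\tilde Q$ gives a solution of order $\ell+1$. ∎

The correction changes lower order terms, so these solutions need not be compatible. However, the solutions of order $\ell$ form a nonempty affine variety, and truncation is a morphism. A nonzero countably generated $\mathbb C$-algebra has a $\mathbb C$-point. Hence there is a compatible sequence of solutions.

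Let $\mathcal O'$ be the inverse limit of the degree $0$ parts of the $B_\ell$. Setting $t=1$ in (5.1) gives
$$\mathcal O'=\mathcal O_1\widehat\otimes\,\mathcal O_2,\qquad \mathcal O_1=\mathbb C[[x]]/(\tilde P),\qquad\mathcal O_2=\mathbb C[[y]]/(\tilde Q).$$
This filtered ring has graded ring $R_1\otimes R_2$, so it is a normal domain. Its ring of $\Gamma$-invariants is $\varprojlim\mathcal O_X/\mathfrak a_\ell=\widehat{\mathcal O}_{X,o}$.

For $\gamma\neq1$ in $\Gamma$, the ideal generated by the elements $\gamma f-f$ has height at least two, because its initial ideal does. Thus $\mathcal O'$ is a connected quasi-étale cover of $\widehat{\mathcal O}_{X,o}$. By the choice of $X$, we conclude that
$$\Gamma=1,\qquad\widehat{\mathcal O}_{X,o}=\mathcal O_1\widehat\otimes\,\mathcal O_2 .\tag{5.4}$$

### 5.2 CONVERGENCE

**Lemma 5.2.** *Each $\mathcal O_i$ is the complete local ring of an algebraic germ $X_i$.*

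**Proof.** The data in (5.4) are defined over a countable algebraically closed field $k\subset\mathbb C$. Let $K$ be the fraction field of $\mathcal O_{2,k}$. The map $\widehat{\mathcal O}_{X_k,o}\to\mathcal O_{2,k}\subset K$ defines a $K$-point of $X_k$.

The finite neighbourhoods of the diagonal commute with completion. So the complete local ring of $X_K$ at this point is
$$K[[x,y']]/(\tilde P(x),\tilde Q(y+y')).$$
By the Jacobian criterion, this is a power series ring in $n_2={\rm rk}\,F_2$ variables over $\mathcal O_{1,k}\widehat\otimes K$.

The field $K$ has the cardinality of the continuum, so it embeds in $\mathbb C$ over $k$. We thus obtain a closed point of $X$ with complete local ring $\mathcal O_1[[z_1,\dots,z_{n_2}]]$. Cut $X$ at this point by regular functions that agree with the $z_j$ to first order. The resulting germ is $X_1$. The argument for $X_2$ is symmetric. ∎

By Artin's approximation theorem [A], $X$ and $X_1\times X_2$ are étale locally isomorphic, by a map that agrees with (5.4) to any prescribed order. In particular, the $X_i$ are klt. Take the order high enough that the initial forms of the generators are unchanged.

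Let $e'$ be the projector onto $T_1$ along $T_2$. By §2.2, applied with functions $u_i$ chosen among these generators, ${\rm in}(e')={\rm in}(e)$. So the endomorphism
$$ee'+(1-e)(1-e')$$
has initial term ${\rm Id}$. Its determinant is a unit, and it is invertible.

It remains invertible when $e$ is replaced by the original projector, since the two are congruent modulo $\mathfrak m\,{\rm End}(T_X)$. Therefore $T_X=T_1\oplus F_2=F_1\oplus T_2$.

### 5.3 INVOLUTIVE SUMMANDS

**Lemma 5.3.** *Let $F$ be an involutive complement of $T_1$ on a product $X_1\times X_2$ of klt germs. An automorphism of the form $(\rho,{\rm pr}_2)$ sends $F$ to $T_2$.*

**Proof.** The sheaf $F$ is a flat connection for ${\rm pr}_2$, with coefficients in the pull-back of the sheaf of reflexive 1-forms of $X_2$. Let $Y\to X_2$ be a resolution whose fibre $Z$ over the origin has simple normal crossings.

By Theorem 2.2, reflexive 1-forms extend to $Y$ and restrict to zero on the components of $Z$. So the connection extends holomorphically to $X_1\times Y$, and parallel transport along $Z$ is trivial.

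For $z\in Z$, parallel transport gives a retraction of a neighbourhood of $(0,z)$ onto $X_1\times\{z\}=X_1$. These retractions agree along $\{0\}\times Z$, so they glue. By properness and normality, they descend to a map $\rho:X_1\times X_2\to X_1$ that is constant along $F$ and satisfies $\rho(x,0)=x$.

The self-map $(\rho,{\rm pr}_2)$ is bijective on the Zariski tangent space, hence is an automorphism of the germ. ∎

This change of product structure leaves $T_1$ unchanged, and the symmetric change leaves $T_2$ unchanged. Applying the lemma in turn to each involutive summand completes the proof of Theorem 1.2. ∎

### 5.4 THE COROLLARIES

**Proof of Corollary 1.1.** Take a local section of $(\Omega^r_X\otimes\det F)^{**}$ with value $1$ on $F$. Contraction with it gives a map
$$T_X\to\big(\textstyle\bigwedge^{r-1}F^*\otimes\det F\big)^{**}=F$$
which is the identity on $F$. So $F$ is a direct summand, and Theorem 1.2 applies. ∎

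**Proof of Corollary 1.2.** The universal quasi-étale cover has at most an isolated singularity. If it is a nontrivial product, both factors are smooth. Hence $X=\mathbb C^n/\Gamma$, and the value of the projector at the origin shows that $\Gamma$ is reducible. The converse is clear. ∎

**Proof of Corollary 1.3.** Locally, $X=(X_1\times X_2)/\Gamma$. The action is diagonal, because it preserves both foliations. Divide by the two subgroups that act trivially on one factor. We obtain the unique product cover whose group acts faithfully on both factors.

This property persists at nearby points, so these covers agree locally on overlaps. Let $\widetilde X_i$ be the functorial resolutions [Ko, Theorem 3.45]. The orbifolds $[(\widetilde X_1\times\widetilde X_2)/\Gamma]$ then glue, together with their two foliations. ∎
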